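# Near-Exact Sparsifiers and a Turing Kernelization Scheme for Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Preprocessing for TREEWIDTH comes with polynomial size guarantees when the parameter is the vertex cover number or the feedback vertex number. For the treewidth $t$ itself, a polynomial kernel would imply NP ⊆ coNP/poly. Chekuri and Chuzhoy showed that a minor of size polynomial in $t$ can retain treewidth $t/\operatorname{polylog} t$, and asked whether a constant fraction can be retained.

We prove that every fraction below one can be retained. For fixed $\varepsilon>0$, every graph of treewidth $t$ has a topological minor with polynomially many vertices in $t$ and treewidth at least $(1-\varepsilon)t$.

The proof also yields a Turing kernelization scheme. A zero-error randomized algorithm finds such a minor, and a tree decomposition of width at most $(1+\varepsilon)t$, in expected polynomial time, using an oracle for TREEWIDTH on graphs of size polynomial in $t$. For small $\varepsilon$, no deterministic polynomial-time algorithm finds such a minor without the oracle, unless NP ⊆ coNP/poly.

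## 1 Introduction

Programs that compute treewidth usually shrink their input first. Bodlaender, Jansen and Kratsch [7] studied what can be proved about this step. They reduced any instance of TREEWIDTH to $O(\mathrm{vc}^3)$ or $O(\mathrm{fvs}^4)$ vertices, where vc and fvs are its vertex cover number and feedback vertex number. Jansen [18] improved the first bound to $O(\mathrm{vc}^2)$. Both parameters can be arbitrarily large on graphs of treewidth two. They were chosen because a polynomial kernel for the natural parameter, the treewidth $t$, implies NP ⊆ coNP/poly [5, 15].

That lower bound leaves two questions open. Is the treewidth of a graph, up to a small error, always caused by a minor of size polynomial in $t$? And can the hard part of computing it be confined to instances of that size?

For the first question, Lagergren [21] showed that a minor with $2^{O(t^5)}$ edges retains the treewidth exactly. Chekuri and Chuzhoy [12] find, in randomized polynomial time, a subcubic topological minor with $O(t^4)$ vertices and treewidth $\Omega(t/\operatorname{polylog}t)$. They left open whether minors of polynomial size can retain a constant fraction of the treewidth. For the second question, Lokshtanov et al. [22] asked for a constant-factor approximate kernel for TREEWIDTH. They also proposed approximate Turing kernels, which Hols et al. [17] developed for other problems.

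**Our work.** We answer both questions positively, with any prescribed relative error. Throughout, $\varepsilon\in(0,1)$ is rational.

**Theorem 1.** *Every graph of treewidth $t$ has a topological minor with $(t+2)^{O(1/\varepsilon^8)}$ vertices and treewidth at least $(1-\varepsilon)t$.*

**Theorem 2.** *There is a zero-error randomized algorithm that, given an $n$-vertex graph of treewidth $t$, computes a tree decomposition of width at most $(1+\varepsilon)t$ and a topological minor as in Theorem 1. It runs in expected time $(t+2)^{O(1/\varepsilon^8)}n^{O(1)}$, using an oracle that decides TREEWIDTH on graphs with $(t+2)^{O(1/\varepsilon^8)}$ vertices.*

The oracle is exact, as in ordinary Turing kernelization. We make no claim for the approximate oracles that [17] also allows.

The reduction removes edges in many small steps, so it cannot afford an error in each step. We therefore introduce a relaxation of treewidth and preserve it *exactly*. In the relaxation, separators have size at most $k$, while bags may have the slightly larger size $K$.

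Suppose that simplifying one region of the graph turns a no-instance into a yes-instance. Then the instance has a decomposition that fails only in that region. The difference $K-k$ forces such a failure to be strongly connected to both of its sides. Among polynomially many failures, many are therefore arranged in series, and two of these can be compared to repair one of them.

Several ingredients have earlier sources:

- Separate bounds on separators and bags occur in [14, 16].
- The reduction to a small terminal set is due to Korhonen and Lokshtanov [19].
- We shrink subgraphs with small boundary, as in protrusion replacement [6].
- Lemma 6 adapts the matroid method of Kratsch and Wahlström [20] to a choice between deletion and contraction, of the kind studied in [13].
- The comparison in Section 5.4 uses the principle behind typical sequences [8].

**Organization of the paper.** Section 2 contains preliminaries and Section 3 defines the relaxation. Section 4 gives two reduction rules and derives Theorem 1 from a selection lemma, which is proved in Section 5. Section 6 proves Theorem 2. Section 7 gives the lower bound, and Section 8 concludes.

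## 2 Preliminaries

### 2.1 Graphs and separations

Graphs may have loops and parallel edges. For a set $X$ of edges of $G=(V,E)$, write $\overline X=E\setminus X$, and let $V(X)$ be the set of vertices incident with $X$. The *boundary* of $X$ is $\partial X=V(X)\cap V(\overline X)$, and its *order* is $f(X)=|\partial X|$. The contribution of each single vertex to $f$ is symmetric and submodular, and hence so is $f$.

A *triple* is an ordered partition of $E$ into three possibly empty parts. Its *bag* is the set of vertices incident with at least two parts. This is the union of the boundaries of any two parts. One triple is *no worse* than another if its bag size and its three orders are at most the corresponding numbers of the other.

### 2.2 Treewidth

We use the usual definitions of tree decomposition and treewidth $\mathrm{tw}(G)$. The *torso* of $U\subseteq V$ is obtained from $G[U]$ by making the neighborhood of each component of $G-U$ a clique. A *torso decomposition covering $W$* is a tree decomposition of the torso of some $U\supseteq W$.

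**Proposition 1** (Korhonen and Lokshtanov [19, Section 2.1]). *Let $W$ be a largest bag of a tree decomposition of $G$. Given a torso decomposition covering $W$ with bags of size less than $|W|$, one can compute in polynomial time a tree decomposition of $G$ with bags of size at most $|W|$ and with fewer bags of size $|W|$.*

### 2.3 Lemmata

An edge set $F$ is *linked into* $X$ if $f(F\cap X')\ge f(F)$ for every $X'\supseteq X$. The next lemma is a standard uncrossing step; compare [1, 4, 19]. We call it *pushing $F$ into $X_1$*.

**Lemma 1.** *If $(X_1,X_2,X_3)$ is a triple and $F$ is linked into $X_1$, then $(X_1\cup F,\,X_2\setminus F,\,X_3\setminus F)$ is no worse.*

*Proof.* For $X'\supseteq X_1$, submodularity gives $f(X'\cup F)\le f(X')$. Taking $X'=X_1,\overline{X_2},\overline{X_3}$ bounds the orders. Let $\beta$ and $\beta'$ be the old and new bags. It suffices to show that
$$|\beta'|+f(F\cap X_1)\le|\beta|+f(F).$$
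A vertex of $\beta'\setminus\beta$ lies in $\partial F$. A vertex of $\partial(F\cap X_1)\setminus\partial F$ lies in $\beta$. A vertex counted twice on the left has an edge in $F\cap X_1$ and an edge outside $F\cup X_1$, so it is counted twice on the right. ∎

We also need an order function that does not depend on the surrounding graph. For $F\subseteq R\subseteq E$ and $S\supseteq\partial R$, put
$$\partial_SF=V(F)\cap\big(S\cup V(R\setminus F)\big),\qquad f_S(F)=|\partial_SF|.$$
This is the order of $F$ in the hypergraph formed by $R$ and one extra edge $e_S$ with vertex set $S$. The difference $f_S(F)-f(F)$ counts the vertices of $S\cap V(F)$ that have all their edges in $F$, so it is monotone in $F$. This gives the following.

**Observation 1.** *If $f_S(F\cap X')\ge f_S(F)$ for all $X'\supseteq X$, then $F$ is linked into $X$.*

## 3 A relaxation of treewidth

Fix an integer $K\ge1$, and put $\delta=\lfloor\varepsilon K\rfloor$ and $k=K-\delta\ge1$. We write poly for a quantity bounded by $(K+1)^{O(1/\varepsilon^8)}$.

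### 3.1 Layouts

An *instance* $(G,W)$ is a graph $G$ with an additional loop, called a *terminal*, at each vertex of $W$. Its edge set $E$ includes the terminals. An edge set is *free* if it contains no terminal. It is *trivial* if it is free or consists of one terminal.

A triple is *admissible* if its bag has size at most $K$ and, for each part $X$, either $f(X)\le k$ or one of $X,\overline X$ is free. Pushing a free linked set preserves admissibility.

**Definition 1.** A *layout* is a tree with at least one internal node, all internal nodes having degree three, whose leaves are labeled by trivial sets that partition $E$. Empty labels are allowed. The triple displayed at each internal node must be admissible. An instance is *feasible* if it has a layout.

Each tree edge partitions $E$ into two *sides*. Deleting any edge, or contracting a nonterminal edge, preserves feasibility.

**Lemma 2.** *(a) If $\mathrm{tw}(G)<k$, then $(G,W)$ is feasible.*

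*(b) If $(G,W)$ is feasible, then there is a torso decomposition covering $W$ with bags of size at most $K$. It can be found with polynomially many feasibility tests. Each tested instance arises from a subinstance by making at most $K$ vertices a clique and giving them terminals.*

*Proof.* (a) Take a tree decomposition with bags of size at most $k$. Attach each edge as a new leaf to a node whose bag contains its ends. Make the internal degrees three by duplicating nodes and adding empty leaves. The bag of each triple lies in an original bag.

(b) We recurse on pairs $(D,S)$, where $D$ is a connected vertex set meeting $W$ and $S=N_G(D)$. The instance of the pair is $G[D\cup S]$, with $S$ made a clique and with terminals on $(W\cap D)\cup S$. We keep this instance feasible. Initially $D$ is a component of $G$ meeting $W$.

We claim that $|S|<K$, and that for some $v\in D$ the instance stays feasible when $v$ is joined to $S$ and given a terminal. If $S=\emptyset$, take $v\in W\cap D$. Otherwise fix a layout. For a vertex $u$, let $\mathcal T_u$ be the smallest subtree containing the leaves that have an edge at $u$. An internal node belongs to $\mathcal T_u$ exactly when its bag contains $u$.

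Consider the subtrees $\mathcal T_u$ for $u\in S$, the subtree $\bigcup_{v\in D}\mathcal T_v$, and the subtree spanned by the terminals. They intersect pairwise, so they share a node $z$. This node is not a terminal leaf, since such a leaf involves only one vertex. Thus $z$ is internal, and its bag contains $S$ and some $v\in D$.

Every vertex of this bag lies in at least two of the three boundaries at $z$. At least two tree edges at $z$ have terminals on both sides, so one such edge has $v$ in its boundary. Subdivide it and attach the terminal at $v$, if it is missing. Likewise, attach each missing edge $uv$ with $u\in S$ to a tree edge whose boundary contains $u$ and $v$. No existing boundary changes, and free sides stay free. This proves the claim.

Find such a $v$ by testing and output the bag $S\cup\{v\}$. Recurse on the components of $D-v$ that meet $W$; their instances are subinstances of the tested one. The recursion trees, joined at an empty bag, decompose the torso of the chosen vertices. Indeed, the neighborhood of every discarded component lies in one bag. ∎

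### 3.2 Gaps and havens

Let $R$ be a free set. An *$R$-gap* is a triple $(A,C,B)$ with $C\subseteq R$ and $f(A),f(B)\le k$. Its bag may be too large. An *$R$-layout* is defined like a layout, except that internal nodes may also display $R$-gaps.

An *$R$-haven* is a family of edge sets, called *small*, such that:

1. trivial sets are small, and subsets of small sets are small;
2. no admissible triple and no $R$-gap has three small parts;
3. if $f(X)\le k$, then $X$ or $\overline X$ is small.

A *haven* is an $\emptyset$-haven. In condition 3 exactly one side is small, because $(X,\emptyset,\overline X)$ is admissible.

The following variant of the duality theorem of Seymour and Thomas [26] is proved by the method of [14, 23].

**Lemma 3.** *An instance without an $R$-layout has an $R$-haven.*

*Proof.* Choose a maximal family $\mathcal A$ that contains the trivial sets, is closed under subsets, and admits no $R$-layout even when all members of $\mathcal A$ are allowed as leaves. Conditions 1 and 2 hold.

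Call $X$ *undecided* if $f(X)\le k$ and $X,\overline X\notin\mathcal A$. Suppose $X$ is undecided, and choose minimal undecided sets $A\subseteq X$ and $B\subseteq\overline X$.

By maximality, there is an $R$-layout whose leaves are in $\mathcal A$ or are subsets of $A$. Some leaf $A'\subseteq A$ is not in $\mathcal A$. Its complement contains $\overline A$, so it is not in $\mathcal A$ either. Both sets therefore contain terminals, and $f(A')\le k$. By minimality $A'=A$, and this is the only leaf outside $\mathcal A$. Obtain a second layout in the same way for $B$.

Choose $F$ of minimum order with $A\subseteq F\subseteq\overline B$. Then $F$ is linked into $A$, and $\overline F$ is linked into $B$. At every internal node of the first layout, push $F$ into the part containing $A$. That part is not free, so admissible triples and gaps remain such. The leaf $A$ becomes $F$ and the other leaves shrink. Do the same with $\overline F$ in the second layout.

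Now delete the leaves $F$ and $\overline F$ and join their neighbors. All leaves of the result are in $\mathcal A$, a contradiction. ∎

The next lemma is how we use the difference between $K$ and $k$.

**Lemma 4.** *In a haven, let $X$ be small and let $f(X),f(X')\le k$. Suppose that $X^+\supseteq X\cup X'$, that $X^+\setminus X$ is free, and that $|\partial X\cup\partial X^+|\le K$. Then $X'$ is small.*

*Proof.* Choose $F$ of minimum order with $X'\subseteq F\subseteq X^+$. Then $f(F)\le k$, and $\overline F$ is linked into $\overline{X^+}$. Pushing it turns $(\overline{X^+},X,X^+\setminus X)$ into the admissible triple $(\overline F,X\cap F,F\setminus X)$. The last two parts are small, so $\overline F$ is not. Hence $F$ and its subset $X'$ are small. ∎

## 4 A polynomial sparsifier for treewidth

A *piece* is a graph $P$ without isolated vertices, given with a set $S$ of at most $6K$ vertices and a tree decomposition with bags of size at most $3K$. A *host* of $P$ is an instance that contains $P$, in which $E(P)$ is free and $\partial E(P)\subseteq S$. An operation on $P$ is *safe* if it changes the feasibility of no host. We show that every sufficiently large piece admits a safe deletion or contraction.

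### 4.1 Many flaps

Let $S\subseteq Y\subseteq V(P)$. A *flap* of $Y$ is either the set of edges incident with one component of $P-Y$, or a single edge with all its ends in $Y$. Our first rule is related to the common neighbors rule used in [7].

**Rule 1** (Many flaps). For each $Y'\subseteq Y$ with $|Y'|\le3$, mark $K+1$ flaps $D$ with $Y'\subseteq V(D)$, or all such flaps if there are fewer. If some flap is unmarked, delete one unmarked flap.

If the rule does not apply, there are at most $(K+1)(|Y|+1)^3$ flaps.

**Lemma 5.** *Rule 1 is safe.*

*Proof.* Let $D$ be the deleted flap, put $Y_D=V(D)\cap Y$, and take a layout of a host without $D$.

Every internal node has a part $X$ with $Y_D\subseteq V(X)$. Otherwise, choose for each part a vertex of $Y_D$ not incident with it. These at most three vertices are incident with $K+1$ marked flaps. At most $K$ flaps have a bag vertex outside $Y$, so one of the marked flaps lies within a single part. This is a contradiction.

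Follow these parts through the tree. We reach either a leaf $X$ with $Y_D\subseteq V(X)$, or a tree edge whose boundary contains $Y_D$. If we reach a free leaf, add $D$ to it. Otherwise subdivide the last tree edge and attach $D$ as a new leaf. The old boundaries do not change. The new node is admissible; for a terminal leaf this holds because $|Y_D|\le1$. ∎

### 4.2 A large flap

In a large flap we can remove an edge so that any resulting failure is confined to gaps.

**Lemma 6.** *Let $R$ be an edge set and $Y$ a vertex set with $|R|>(2|Y|+1)^9$. There is a deletion or contraction of one edge of $R$, depending only on $R$ and $Y$, with the following property. If $R$ is free in an instance $G$, if $\partial R\subseteq Y$, and if the resulting instance $G'$ is feasible, then $G$ has an $R$-layout.*

*Proof.* We first work in the hypergraph $R+e_Y$. Write $g=f_Y$, and let $g'$ be the order function after the operation under consideration. Put
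$$\rho(F)=\min\{g(F'):F\subseteq F'\subseteq R\}.$$
Call an operation on $e$ *bad* if $R-e$ is the union of at most three nonempty sets $F$ with $g'(F)<\rho(F+e)$. Loops are only deleted.

**Claim 1.** *Some operation is not bad.*

*Proof.* By Menger's theorem, $\rho(F)$ is the maximum number of disjoint paths in $R$ from $V(F)$ to $Y$. This is the rank of $V(F)$ in a gammoid, and gammoids are representable over the reals [24]. So there are vectors $a_v\in\mathbb R^{|Y|}$ with $\rho(F)=\dim\operatorname{span}\{a_v:v\in V(F)\}$.

Say that $F$ *spans* $e$ if $\rho(F+e)=\rho(F)$. Supersets of such a set also span $e$. Say that $F$ is *tight* if $\rho(F)=g(F)$. If $F_1,F_2$ are tight and $F_1\cap F_2\subseteq F'\subseteq R$, then submodularity gives $g(F')\ge g(F'\cap F_1)\ge g(F_1\cap F_2)$. Hence $F_1\cap F_2$ is tight.

Suppose all operations are bad, and fix $e$. Let $F_1$ be one of the sets witnessing this for deletion, and suppose it spans $e$. Then both $g(F_1)$ and $g(F_1+e)$ exceed $g'(F_1)$. This forces $e=uv$ with $u\ne v$, where all other edges at $u$ lie in $F_1$ and no edge at $v$ does. Moreover $g(F_1+e)=g'(F_1)+1$, so $F_1+e$ is tight.

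Let $F_2$ be one of the sets for contraction, and suppose it spans $e$. The same two inequalities force each end of $e$ to have an edge in $F_2$ and an edge outside $F_2+e$. Again $g(F_2+e)=g'(F_2)+1$, so $F_2+e$ is tight.

Put $F=F_1\cap F_2$. Then $F+e$ is tight, and its boundary is that of $F$ together with the new vertex $v$. So $\rho(F+e)=g(F)+1>\rho(F)$.

It follows that no intersection of a deletion set and a contraction set spans $e$. For a loop, no deletion set spans $e$. In both cases $R-e$ is covered by at most nine sets that do not span $e$.

Represent each edge $uv$ by the point $(a_u,a_v)$. For each covering set there is a linear form that vanishes on its edges but not on $e$. The product of these forms vanishes on $R-e$ but not on $e$. These $|R|$ polynomials are linearly independent, have degree at most nine, and have $2|Y|$ variables. Thus $|R|\le(2|Y|+1)^9$, a contradiction. ∎

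Fix an operation, on an edge $e$, that is not bad.

**Claim 2.** *Every triple of $G'$ has a* lift*: a triple of $G$ that is no worse, agrees with it outside $R$, and leaves the parts disjoint from $R$ unchanged.*

*Proof.* Since the operation is not bad, some part $X$ has $F_0=X\cap R\ne\emptyset$ and satisfies $g'(F')\ge\rho(F_0+e)$ whenever $F_0\subseteq F'\subseteq R-e$. Choose $F\supseteq F_0+e$ with $g(F)=\rho(F_0+e)$. We always have $g'(F-e)\le g(F)$, so equality holds. By Observation 1, $F-e$ is linked into $X$ in $G'$.

Push $F-e$ into $X$, undo the operation, and put $e$ in this part. The last two steps change no order and no bag size, for the following reasons. For a deletion, $g'(F-e)=g(F)$ means that every end of $e$ in $\partial_YF$ is incident with $F-e$. For a contraction, it means that at most one end lies in $\partial_YF$, and that if one does, the merged vertex is incident with $F-e$. ∎

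Suppose now that $G'$ has a layout and $G$ has no $R$-layout. Take an $R$-haven of $G$. At each internal node of the layout, fix a lift and point to a part whose lift is not small. No node points to a leaf, so two adjacent nodes point to each other.

Both sides of the tree edge between them contain terminals, so its order is at most $k$. We obtain sets $X,X'$ of order at most $k$ in $G$ that agree outside $R$, with $X$ and $\overline{X'}$ small. One of $X\cap X'$ and $X\cup X'$ has order at most $k$. Hence one of
$$(X\cap X',\,X'\setminus X,\,\overline{X'}),\qquad(X,\,X'\setminus X,\,\overline{X\cup X'})$$
is an $R$-gap with three small parts, a contradiction. ∎

**Definition 2.** An *event at* $R\subseteq E(P)$ consists of a host, an $R$-layout of it, and a node displaying an $R$-gap $(A,C,B)$. The event is *live* if the host has a haven in which $A$ and $B$ are small.

**Lemma 7.** *If the operation of Lemma 6 on a flap $R$ changes the feasibility of a host, then that host has a live event at $R$.*

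*Proof.* The host is infeasible, so it has a haven. It also has an $R$-layout. Orient each tree edge away from a small side, orienting leaf edges away from the leaves. A sink is an internal node with three small parts. It is not admissible, so it displays a gap. ∎

The main step is to show that only polynomially many flaps can have live events. Its proof is postponed to Section 5.

**Lemma 8** (Selection lemma). *There is a number $N=\mathrm{poly}$ with the following property. Let $Q_1,\dots,Q_N$ be disjoint nonempty connected subsets of $V(P)\setminus S$, and let $R_i$ be the set of edges incident with $Q_i$. Given one event at each $R_i$, possibly with different hosts, a deterministic polynomial-time algorithm finds one that is not live.*

**Rule 2** (Large flaps). If $Y$ has $N$ flaps with more than $(2|Y|+1)^9$ edges each, choose one at which there is no live event, and apply the operation of Lemma 6 to it.

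Such a flap exists by Lemma 8, and the rule is safe by Lemma 7. It does not identify two vertices of $S$.

### 4.3 The sparsifier

**Theorem 3.** *There is a number $s=\mathrm{poly}$ such that every piece can be reduced to at most $s$ edges by safe deletions and contractions.*

*Proof.* Put $y=6K(N+1)$ and $s=2(K+1)(y+1)^3(2y+1)^9$. Suppose $|E(P)|>s$.

Assign each edge to a node of the tree decomposition whose bag contains its ends. Choose at most $2N$ nodes whose removal leaves subtrees with at most $|E(P)|/(2N)$ assigned edges each. Let $Y$ be the union of $S$ and their bags. Then $|Y|\le y$, and every flap has at most $|E(P)|/(2N)$ edges.

If Rule 1 does not apply, the flaps with at most $(2y+1)^9$ edges contain at most $s/2$ edges in total. So at least $N$ flaps are larger, and Rule 2 applies. The result of either rule is a smaller piece. ∎

*Proof of Theorem 1.* We may assume $t\ge1$. Put $K=t$. Take a tree decomposition of width $t$ with as few bags of size $t+1$ as possible, and let $W$ be such a bag. By Proposition 1 and Lemma 2(b), the instance $(G,W)$ is infeasible.

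Its nonterminal edges form a piece with $S\subseteq W$. Theorem 3 gives an infeasible instance on a minor $G^*$ of $G$ with at most $s$ edges. By Lemma 2(a), $\mathrm{tw}(G^*)\ge k\ge(1-\varepsilon)t$.

Remove loops, parallel edges and isolated vertices from $G^*$. Take a model of $G^*$ by trees whose leaves are all ends of the edges joining different trees. Suppress the tree vertices of degree two that are not such ends. The result is a topological minor of $G$ with at most $4s$ vertices that contains $G^*$ as a minor. ∎

## 5 Proof of the selection lemma

We first find many events that occur in series. We then isolate a stretch of this series on which orders split into an inner and an outer term. We show that the layout of a live event must traverse this stretch. Finally, we compare two traversals.

Let $(A_i,C_i,B_i)$ be the gap of event $i$. Call the at most $2k$ vertices of $\partial A_i\cup\partial B_i$ its *tokens*. Put
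$$d=\delta+1,\quad c=\lceil12K/d\rceil,\quad\tau=d/c,\quad m=\lceil2K/\tau\rceil+1,\quad\eta=\tau/(4m).$$
Since $d>\varepsilon K$, we have $c=O(\varepsilon^{-1})$, $m=O(\varepsilon^{-2})$ and $K/\eta=O(\varepsilon^{-4})$. Since $9\eta<d$, **every set of at most $9\eta$ vertices has at most $\delta$ vertices**.

The algorithm performs tests that every live event passes. It returns any event that fails a test, so we assume that all tests succeed. The first test is that $A_i$ and $B_i$ both contain terminals. If $B_i$ were free in a live event, then both $A_i$ and $\overline{A_i}$ would be small; the case of $A_i$ is symmetric.

All minimizations below are submodular minimizations over intervals of a subset lattice, so they take polynomial time [25].

### 5.1 Arranging events in series

The first lemma finds a scale at which almost all nearby tokens of an event are close to its own gap.

**Lemma 9.** *For every $M'$ there is an $N=((K+1)M'/\varepsilon)^{O(K/\eta)}$ such that, from $N$ events, we can select $M'$ events and find sets $H,T,U_i$ with these properties:*

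1. *$H\subseteq V(P)\setminus(S\cup T)$, $N_P(H)\subseteq T$, and $|T|\le6K$.*
2. *The sets $U_i$ are connected, disjoint and pairwise nonadjacent, with $Q_i\subseteq U_i\subseteq H$.*
3. *Event $i$ has no token in $U_j$ for $j\ne i$. The set $Z_i$ of its tokens in $H\setminus U_i$ has size at most $\eta$.*

*Proof.* Put $h=\lceil2K/\eta\rceil$, $M_1=(4k+1)M'$ and $N=84K^2(14hM_1^2)^h$. Make the tree decomposition of $P$ rooted and binary. For each $i$, put a pebble on a node whose bag meets $Q_i$.

We construct node sets $\mathcal N_0\subseteq\dots\subseteq\mathcal N_h$ that are closed under least common ancestors. Taking this closure at most doubles a set. Choose a nonempty $\mathcal N_0$ of size at most $14K$ whose bags cover $S$. To obtain $\mathcal N_{j+1}$, add at most $6hM_1^2|\mathcal N_j|$ nodes so that each remaining subtree has at most $N/(6hM_1^2|\mathcal N_j|)$ pebbles, and take the closure. Thus $|\mathcal N_{j+1}|\le14hM_1^2|\mathcal N_j|$.

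Let $Y_j$ be the union of the bags of $\mathcal N_j$. Since $|Y_h|\le N/2$, at least $N/2$ sets $Q_i$ avoid $Y_h$. For these, let $U_i^j$ be the component of $P-Y_j$ containing $Q_i$. For some $j<h$, at most $\eta$ tokens of $i$ lie in $U_i^j\setminus U_i^{j+1}$.

At least $N/(2h)$ events share this $j$. Of these, at least $N/(6h|\mathcal N_j|)$ have their pebbles in the same component of the tree minus $\mathcal N_j$. That component has at most two neighbors in $\mathcal N_j$. Let $T$ be the union of their bags.

By the pebble bound, $M_1^2$ of these events have distinct sets $U_i^{j+1}$. There are two cases.

- If $M_1$ of them have the same set $U_i^j$, keep those, call that set $H$, and put $U_i=U_i^{j+1}$.
- Otherwise keep $M_1$ events with distinct sets $U_i^j$, and put $U_i=U_i^j$.

Draw an arc from $i$ to $i'\ne i$ if $U_{i'}$ contains a token of $i$. Outdegrees are at most $2k$, so we can greedily select $M'$ events with no arcs between them. In the second case, let $H$ be the union of their sets $U_i$. ∎

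Let $E_H$ and $E_i$ be the sets of edges incident with $H$ and $U_i$. In every host, $E_H$ is free and $\partial E_H\subseteq T$. We call $E_i$ the *core* of event $i$. The cores are disjoint, and $C_i\subseteq R_i\subseteq E_i$.

An edge set may *contain* a core, *miss* it (be disjoint from it), or *split* it. If $X$ splits $E_i$, then $\partial X$ meets $U_i$. So $X$ splits at most $f(X)$ cores. Similarly, all but $K$ cores lie within single parts of a triple whose bag has size at most $K$.

**Lemma 10.** *From $M^{c^2}$ events as in Lemma 9, we can either find one that is not live, or select $M$ and number them so that:*

*(a) $A_j$ contains every core $i<j$, and $B_j$ contains every core $i>j$.*

*(b) Take $m$ sets of cores, each entirely preceding the next, and a triple of a host with bag size at most $K$. Then in one of these sets, all unsplit cores lie in the same part.*

We call such a sequence a *series*. Subsequences of a series are again series.

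*Proof.* A *right path* of $i$ is a path in $E_H$ from $V(C_i)$ to $T$ that avoids $V(A_i)$ and meets $T$ only in its last vertex. *Left paths* avoid $V(B_i)$ instead.

A live event has $d$ disjoint right paths. Otherwise, by Menger's theorem, a set $\Sigma$ of at most $\delta$ vertices meets them all. Let $U$ consist of the vertices reachable from $V(C_i)$ in $E_H$ after deleting $V(A_i)\cup\Sigma$. Then $U\subseteq H$. Let $X^+$ consist of $A_i$, $C_i$ and all edges incident with $U$. We have $\partial X^+\subseteq\partial A_i\cup\Sigma$. By Lemma 4, $A_i\cup C_i=\overline{B_i}$ is small, a contradiction.

The same holds for left paths. We test this, and fix $d$ disjoint paths of each kind for every event.

Among any $c$ subsets of $T$ of size $d$, two share more than $\tau$ vertices. Otherwise their union would have at least $cd-\binom c2\tau>6K$ vertices. By the constructive Erdős–Szekeres bound, a graph on $r^c$ vertices with no independent set of size $c$ has a clique of size $r$. Applying this twice gives $M$ events, any two of which share more than $\tau$ right endpoints and more than $\tau$ left endpoints in $T$.

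We use the following fact, and its analogue for $B_j$.

(∗) *If a subpath of a fixed path avoids $Z_j$, starts in $V(A_j)$ and ends outside $V(A_j)$, then it meets $U_j$.*

Indeed, its last vertex in $V(A_j)$ lies in $\partial A_j\cap H$.

(a) For $i\ne j$, the core $E_i$ lies in $A_j$ or in $B_j$. Suppose $E_i\subseteq A_j$ and $E_j\subseteq A_i$. Some right path of $i$ ends at a right endpoint of $j$ and avoids $Z_j$. By (∗) it meets $U_j\subseteq V(A_i)$, which is impossible. Symmetrically, we cannot have both $E_i\subseteq B_j$ and $E_j\subseteq B_i$. So we obtain a tournament by writing $i\to j$ when $E_i\subseteq A_j$ and $E_j\subseteq B_i$.

Suppose $i\to j\to l\to i$. Since $\tau\ge2\eta$, some right path of $i$ ends at a right endpoint of $j$ and avoids $Z_j\cup Z_l$. It meets $U_j$. On the way it passes from $V(B_l)$ to a vertex outside $V(B_l)$, so it meets $U_l\subseteq V(A_i)$. This is again impossible. The tournament is therefore transitive.

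(b) Otherwise there are indices $j_1<\dots<j_{2m}$ such that the cores $j_{2a-1}$ and $j_{2a}$ lie in different parts, for each $a$. More than $\tau-2m\eta=\tau/2$ right paths of $j_1$ end at a right endpoint of $j_{2m}$ and avoid all the sets $Z_{j_a}$.

By (∗), each such path meets $U_{j_{2m}}$. Applying (∗) to initial segments shows that its first visits to $U_{j_2},\dots,U_{j_{2m}}$ occur in this order. So it has $m$ disjoint subpaths, each of which contains a bag vertex. The bag then has more than $m\tau/2>K$ vertices, a contradiction. ∎

### 5.2 Corridors

We next separate a stretch of the series from the rest of the host. Let $L,\Gamma,L'$ be disjoint subsets of $E_H$. A vertex is *inner* if it lies in $H\cap V(\Gamma)$ and all its edges lie in $L\cup\Gamma\cup L'$. In a host, put $\Omega=E\setminus(L\cup\Gamma\cup L')$. For $I\subseteq\Gamma$ and $O\subseteq\Omega$, define:

- $\langle I,O\rangle=L\cup I\cup O$;
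- $\sigma(I)$, the set of inner vertices in $\partial(L\cup I)$, and the *load* $\ell(I)=|\sigma(I)|$;
- $\pi(O)$, the set of noninner vertices in $\partial(L\cup O)$.

The function $\sigma$ does not depend on the host. Put $J_j=A_j\cap\Gamma$.

Given indices $p<q$, call a set $X$ *anchored* if it contains all but at most $k$ of the cores $i\le p$, and misses all but at most $k$ of the cores $i>q$. An *inner core* is a core contained in $\Gamma$ with index in $(p,q]$.

**Lemma 11.** *From a series of length $O(K^2(r+K^2))$, with a sufficiently large constant, we can compute $p,q,L,\Gamma,L'$ with at least $r$ inner cores such that, in every host:*

*(a) Every noninner vertex of $V(\Gamma)$ is incident with both $L$ and $L'$. Consequently $\partial\langle I,O\rangle$ is the disjoint union of $\sigma(I)$ and $\pi(O)$.*

*(b) If $X$ is anchored, then $L$ is linked into $X$ and $L'$ is linked into $\overline X$.*

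*Moreover, every inner core $j$ satisfies*

*(c) $|\partial_TL\setminus V(A_j)|\le\eta$, $\ |\partial_TL'\setminus V(B_j)|\le\eta$, and $|\sigma(J_j)\setminus U_j|\le3\eta$.*

We call these data a *corridor*.

*Proof.* Let $M$ be the length of the series. Work in the hypergraph $E_H+e_T$, with order function $f_T$. For $0\le p\le M$ put
$$g_p(X)=(k+1)f_T(X)+|\{i\le p:E_i\not\subseteq X\}|+|\{i>p:E_i\cap X\ne\emptyset\}|.$$
Checking each term gives, for $p\le q$,
$$g_q(X)+g_p(X')\ge g_p(X\cap X')+g_q(X\cup X').\tag{1}$$

Let $\mu_0(p)$ and $\mu_1(p)$ be the minima of $g_p$ over sets without and with $e_T$. Both are at most $7K(k+1)+1$, as is seen from $A_j\cap E_H$ with $j=\max(p,1)$. By (1), the integer $\mu_1(p)-\mu_0(p)$ is nonincreasing in $p$. It takes $O(K^2)$ values. So it has equal values at some $p<q$ with $q-p\ge r+14K(k+1)+2$.

Let $X$ attain $\mu_0(q)$ and let $X'$ attain $\mu_1(p)$. Put
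$$L=X\cap X',\qquad\Gamma=X\setminus X',\qquad L'=E_H\setminus(X\cup X').$$
A core in $(p,q]$ that is not contained in $\Gamma$ contributes to $g_q(X)$ or to $g_p(X')$. So there are at least $r$ inner cores. By the choice of $p$ and $q$, equality holds in (1), the set $L$ attains $\mu_0(p)$, and the set $X\cup X'$ attains $\mu_1(q)$.

(a) Equality must hold in the contribution of each vertex to (1). A noninner vertex of $V(\Gamma)$ is incident with $X\setminus X'$ and with $X'\setminus X$, where the latter set includes $e_T$. It contributes to both terms on the left, and hence to both on the right. So it is incident with $L$ and $L'$.

Such a vertex lies in $\partial\langle I,O\rangle$ for all $I,O$. Membership of an inner vertex depends only on $I$, and membership of a vertex outside $V(\Gamma)$ depends only on $O$.

(b) Let $X^*$ contain all but at most $k$ of the cores $i\le p$. Replacing $L$ by $L\cap X^*$ raises the two counting terms of $g_p$ by at most $k$. By minimality and integrality, $f_T(L\cap X^*)\ge f_T(L)$. Now use Observation 1. The argument for $L'$ is symmetric.

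(c) As in (b), $f_T(L\cap A_j)\ge f_T(L)$. A vertex of $\partial_T(L\cap A_j)$ either lies in $\partial_TL\cap V(A_j)$, or is a token of $j$ in $H$ with all its edges in $L$. In the latter case it lies in $Z_j$. This gives the first bound, and the second is symmetric.

A vertex of $\sigma(J_j)$ outside $U_j\cup Z_j$ is not a token, so all its edges lie in one of $A_j,C_j,B_j$. They cannot all lie in $C_j$. If they lie in $B_j$, the vertex belongs to $\partial_TL\setminus V(A_j)$. If they lie in $A_j$, it belongs to $\partial_TL'\setminus V(B_j)$. This gives the third bound. ∎

We apply Lemma 11 twice. After the first application we keep only the inner cores. For each of them, record the set $\Lambda_j=L\cup J_j$. It contains all remaining cores before $j$, and $\partial_T\Lambda_j\subseteq\sigma(J_j)\cup\partial_TL$. Hence, for all remaining $j$ and $b$,
$$|\partial_T\Lambda_j\setminus(U_j\cup V(A_b))|\le4\eta.\tag{2}$$
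The set $L'\cup(\Gamma\setminus J_j)$ has the symmetric property, for the cores after $j$ and with $B_b$ in place of $A_b$.

Now apply Lemma 11 to the remaining series. **From here on, all corridor notation refers to this second application.**

Let $X\subseteq X'$ be anchored. Let $I,I'$ be their intersections with $\Gamma$, and $O,O'$ their intersections with $\Omega$. Pushing $L$ into the first part and then $L'$ into the last shows that
$$\big(\langle I,O\rangle,\ (I'\setminus I)\cup(O'\setminus O),\ \overline{\langle I',O'\rangle}\big)\text{ is no worse than }(X,X'\setminus X,\overline{X'}).\tag{3}$$
The first push does not affect the linkedness of $L'$, since $L\cap L'=\emptyset$. In particular, $\ell(I)+|\pi(O)|\le f(X)$.

### 5.3 Following a layout through the corridor

A layout could place a long stretch of the corridor in a single leaf or side branch. We show that, for a live event in a suitable position, this cannot prevent it from traversing the corridor.

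We first choose these positions. Consider a list of $2r(6K+1)$ inner cores, where $r>K$. Choose $F\subseteq E_H$ to minimize
$$2r\,f_T(F)+|\{i\text{ in the list}:E_i\not\subseteq F\}|.$$
Comparison with $E_H$ shows that $F$ contains at least $2r$ cores of the list. Make the first $r$ of them the new list, and call the others a *right block*. The block has more than $K$ cores. Since $r+K<2r$, the argument of Lemma 11(b) gives:

(†) *$F$ contains the new list, and is linked into every set that contains all but at most $K$ cores of the block.*

Starting from the inner cores, perform this step $m$ times. Then perform its mirror image $m$ times, to obtain $m$ *left blocks*. We arrange that the final list, called the *middle*, has $(10k+12)(k+1)$ cores. Each step divides the length by $12K+2$, so an initial series of length $M=(K+1)^{O(m)}$ suffices. By Lemmata 9 and 10, we can take $N=\mathrm{poly}$.

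For an event $b$ in the middle, put $X_0=A_b$ and $X_1=\overline{B_b}$. Both sets are anchored. Suppose the side $\overline{X_i}$ leads to an internal node of the layout, where it splits into two parts. If one of them, $D$, contains a terminal and $\overline D$ is anchored, put $X_{i+1}=\overline D$. Continue as long as possible, and extend symmetrically into $A_b$ with negative indices.

The result is the *chain* $\dots\subseteq X_0\subseteq X_1\subseteq\cdots$ of $b$. Its members are anchored and have terminals on both sides, so they have order at most $k$. Each *step* $(X_i,X_{i+1}\setminus X_i,\overline{X_{i+1}})$ is admissible or has its middle part in $R_b$.

**Lemma 12.** *If $b$ is live, then the last member of its chain contains an inner core after the middle, and the first member misses an inner core before the middle.*

*Proof.* By symmetry it suffices to treat the last member $X$. Fix a haven in which $A_b$ and $B_b$ are small. Suppose $X$ contains no core of a right block.

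Then $\overline X$ contains both a core and a terminal, so it is not a leaf. Let $(X,D,D')$ be the next triple. It is admissible, since the chain would have continued through a gap. By Lemma 10(b), all unsplit cores of some right block lie in one part. This part is not $X$, so assume it is $D$. Let $F$ be the set of this block. By (†), $F$ contains $R_b$ and is linked into $D$.

We claim that $X_i\setminus F$ is small for every $i\ge1$. For $i=1$ it is a subset of $A_b$. A step with its middle part in $R_b$ does not change this set. At an admissible step, push $F$ into $\overline{X_{i+1}}\supseteq D$. The other two parts of the resulting admissible triple are small, by induction and because $X_{i+1}\setminus X_i\subseteq B_b$. Hence $X_{i+1}\setminus F$ is small.

Pushing $F$ at $(X,D,D')$ shows in the same way that $D\cup F$ is not small. So $D$ contains a terminal. Put $X'=\overline D$. Then $X'$ and $X'\setminus F$ have order at most $k$, and $X'\setminus F$ is small.

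The chain stopped, so $X'$ is not anchored. Since $X'\supseteq A_b$ splits at most $k$ cores, it contains some core $j>q$. By (2),
$$|\partial(X'\cup\Lambda_j)\setminus\partial X'|\le4\eta.$$
The triple $(D\cap\Lambda_j,X',D\setminus\Lambda_j)$ therefore has bag size at most $K$. Its first part contains the unsplit cores of the block, so by (†) we can push $F$ into it. This gives
$$|\partial(X'\setminus F)\cup\partial(X'\cup\Lambda_j\cup F)|\le K.$$
By Lemma 4, $X'$ is small. But its complement $D\subseteq B_b$ is also small, a contradiction. ∎

The algorithm tests the conclusion of Lemma 12 for every event in the middle.

### 5.4 Comparing two events

Fix a haven of a host and a set $O\subseteq\Omega$, and put $\theta=k-|\pi(O)|$. Call a set $I\subseteq\Gamma$ with $\ell(I)\le\theta$ *low* if $\langle I,O\rangle$ is small, and *high* otherwise. The next lemma says that the change from low to high takes place at one location along the series.

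**Lemma 13.** *Let $I$ be low and $I'$ high. All cores below are inner cores.*

*(a) No $J$ with $I\cup I'\subseteq J\subseteq\Gamma$ has $|\sigma(I)\cup\sigma(J)|\le\theta+\delta$. No $J\subseteq I\cap I'$ has $|\sigma(I')\cup\sigma(J)|\le\theta+\delta$.*

*(b) If $I$ contains core $j$ and $I'$ misses core $j'$, then $j<j'$.*

*(c) If $I\subseteq I'\subseteq I\cup E_b$, then neither set contains a core after $b$, and neither misses a core before $b$.*

*Proof.* For (a), apply Lemma 4 to the small set $\langle I,O\rangle$, and to the small complement of $\langle I',O\rangle$.

For the other parts we use a consequence of Lemma 11(c). Taking the union of a set with $J_j$ adds at most $3\eta$ vertices to its $\sigma$-set, provided the result contains core $j$. The same holds for intersecting with $J_j$, provided the result misses core $j$.

(b) Suppose $j'\le j$. Put $J=I\cup J_j\cup J_{j'}$ and $I''=I'\cap J_{j'}$. Then
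$$|\sigma(J)\setminus\sigma(I)|\le6\eta,\qquad|\sigma(I'')\setminus\sigma(I')|\le3\eta.$$
Let $\Sigma=\sigma(I')\setminus V(L\cup J_{j'})$.

If $|\Sigma|<3\eta$, then $\sigma(J\cup I')\subseteq\sigma(J)\cup\Sigma$ has at most $9\eta$ vertices outside $\sigma(I)$. This contradicts (a).

Otherwise $\ell(I'')\le\ell(I')\le\theta$, because $\sigma(I'')$ avoids $\Sigma$. As $I''\subseteq J$, part (a) shows that $I''$ is low. But $I''\subseteq I'$ and $|\sigma(I'')\cup\sigma(I')|\le\theta+\delta$, which again contradicts (a).

(c) The two sets agree on all cores other than $b$. If they contain a core $j>b$, use $J=I\cup J_j$ in (a). If they miss a core $j<b$, use $J=I'\cap J_j$. ∎

We now choose the two events. Divide the middle into $10k+12$ consecutive *windows* of $k+1$ cores. A set of load at most $k$ contains or misses some core of each window.

Let $w(x)$ be the least load of a set that contains a core of window $x$ and misses a core of window $x+1$. Taking $J_j$ for the last core $j$ of window $x$ and using (3), we get $w(x)\le k$.

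**Claim 3.** *There are $x,y$ with $y-x\ge5$ such that $w(z)\ge\lambda:=\max(w(x),w(y))$ for all $x<z<y$.*

*Proof.* A position where $w$ is minimum has at least $5(k+1)$ positions on one side, say before it. List position 1, every later position where $w$ is smaller than at all earlier positions, and the chosen minimum. This list has at most $k+2$ members. Two consecutive members are at distance at least five, and they satisfy the claim. ∎

Let $I^-$ and $I^+$ attain $w(x)$ and $w(y)$. Induction over the windows gives:

(‡) *A set of load less than $\lambda$ that misses a core of window $y$ also misses a core of window $x+1$. If it contains a core of window $x+1$, it also contains a core of window $y$.*

For example, if such a set misses a core of window $z+1$, where $x<z<y$, then it contains no core of window $z$, so it misses one.

Let $b_1$ be the first core of window $x+2$, and let $b_2$ be the last core of window $y-1$. More than $2k$ middle cores lie between them.

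For $b\in\{b_1,b_2\}$, consider its chain, and put $I_i=X_i\cap\Gamma$ and $O_i=X_i\cap\Omega$. By (‡), both $I_0$ and $I_1$ have load at least $\lambda$. The *run* of $b$ is the maximal interval of indices that contains 0 and 1 and on which $\ell(I_i)\ge\lambda$. The *extended run* also includes the adjacent index at each end, if it exists. Put
$$\theta_b=\max\{k-|\pi(O_i)|:i\text{ in the run}\}.$$

By (3), $\theta_b\ge\lambda$, and all loads on the extended run are at most $\theta_b$. Every step of the extended run has an index in the run. So by (3) again, each such step satisfies
$$|\sigma(I_i)\cup\sigma(I_{i+1})|\le\theta_b+\delta\quad\text{or}\quad I_{i+1}\setminus I_i\subseteq E_b.\tag{4}$$

**The algorithm returns an event $a\in\{b_1,b_2\}$ for which $\theta_a$ is largest.** Suppose that $a$ is live, and fix a haven that witnesses this. In the next claim, $I_i$ and $O_i$ belong to the chain of $a$.

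**Claim 4.** *Let $i$ be in the run of $a$, and let $\ell(I)\le\lambda$. With respect to $O_i$, the set $I$ is low if it misses a core of window $x+1$, and high if it contains a core of window $y$.*

*Proof.* By Lemma 11(c), $\partial(A_a\cup L)$ has at most $\eta$ vertices outside $\partial A_a$. Since $\langle I_0,O_0\rangle\subseteq A_a\cup L$, Lemma 4 shows that $I_0$ is low with respect to $O_0$. Symmetrically, $I_1$ is high with respect to $O_1=O_0$. Lemma 13(b) now proves the claim for $i=0$.

It remains to show that $I$ has the same status for consecutive indices $i,i+1$ of the run. We may assume $O_i\ne O_{i+1}$, so the step is admissible. Consider the triple
$$\big(\langle I,O_i\rangle,\ O_{i+1}\setminus O_i,\ \overline{\langle I,O_{i+1}\rangle}\big).$$
It is no worse than the triple that (3) gives for this step. For the bag and the first and last parts, this follows from $\ell(I)\le\lambda\le\ell(I_i),\ell(I_{i+1})$. For the middle part, it follows because every vertex incident with both $\Gamma$ and $\Omega$ is also incident with $L$. The terminals are distributed as in the original step, so the triple is admissible.

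Its middle part lies in $A_a$ or $B_a$, so it is small. Hence $\langle I,O_i\rangle$ is small if and only if $\langle I,O_{i+1}\rangle$ is small. ∎

From now on, low and high refer to a set $O_i$ that attains $\theta_a$. By Claim 4, $I^-$ is low and $I^+$ is high.

Consider the extended run of either $b\in\{b_1,b_2\}$. Its sets $I_i$ are subsets of $\Gamma$ with load at most $\theta_b\le\theta_a$. So each of them is low or high, even if $b$ has a different host.

The first of these sets is low:

- If its load is less than $\lambda$, note that it lies in $A_b$ and so misses window $y$. Apply (‡) and Claim 4.
- Otherwise it comes from the first member of the chain, so it misses an inner core before the middle. The low set $I^-$ contains a middle core, so Lemma 13(b) shows that it is not high.

Symmetrically, using $I^+$, the last set is high. Thus some step goes from a low set to a high set. By (4) and Lemma 13(a), the two sets differ only within $E_b$.

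Let $I'$ be the high set of such a step for $b_1$, and let $I$ be the low set of such a step for $b_2$. Together they split at most $2k$ cores. Choose a middle core $j$ between $b_1$ and $b_2$ that neither splits. By Lemma 13(c), $I$ contains core $j$ and $I'$ misses it. This contradicts Lemma 13(b).

Hence $a$ is not live, and Lemma 8 is proved. ∎

## 6 A Turing kernelization scheme for Treewidth

TREEWIDTH is NP-complete [2], so our oracle answers any NP query of size poly. The one step that still needs an algorithm is the choice of a flap in Rule 2. We make this choice by random sampling, in the manner of Bshouty et al. [10] and Cai [11].

**Proposition 2** (Bellare, Goldreich and Petrank [3]). *With an NP oracle, a uniformly random satisfying assignment of a satisfiable Boolean circuit can be generated in expected polynomial time, using queries of size polynomial in the circuit.*

**Lemma 14.** *Suppose an instance has at most $3K$ terminals and is given with a tree decomposition with bags of size at most $3K$. By deleting and contracting nonterminal edges, it can be reduced to at most $s$ nonterminal edges without changing its feasibility. This takes expected time $\mathrm{poly}$ times a polynomial in the input size, using NP queries of size $\mathrm{poly}$.*

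*Proof.* Suppose there are more than $s$ nonterminal edges. Make the decomposition rooted and binary, with a separate leaf for each of these edges. Take a lowest node with more than $s$ edges below it. These at most $2s$ edges form a piece $P$, whose set $S$ consists of its vertices that lie in the bag of this node or carry a terminal.

Compute $Y$ as in Theorem 3. If Rule 1 applies, apply it. Otherwise we obtain $N$ large flaps $R_1,\dots,R_N$. Being bad is an NP property of an operation, so the oracle finds an operation as in Lemma 6 for each flap.

The nonterminal edges outside $P$ also form a piece. By Theorem 3, this piece can be replaced by one with at most $s$ edges, without changing feasibility either before or after an operation on $P$. We use only the existence of this replacement. By Lemma 7, it therefore suffices to find an $i$ such that no host with at most $3s+3K$ edges has a live event at $R_i$.

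After superfluous empty leaves are removed, events in such hosts have encodings of a fixed length $r=\mathrm{poly}$, and these can be recognized in polynomial time. Let $\mathcal E_i$ initially be the set of encodings of events at $R_i$. While every $\mathcal E_i$ is nonempty, perform the following round.

1. Draw $x_i\in\mathcal E_i$ uniformly and independently for each $i$.
2. For each $i$, remove from $\mathcal E_i$ every $x$ such that the algorithm of Lemma 8 returns $i$ on $(x_1,\dots,x_{i-1},x,x_{i+1},\dots,x_N)$.

The sets are represented by the stored samples. The oracle tests whether they are empty, and Proposition 2 lets us sample from them. A live event is never removed. So when some $\mathcal E_i$ becomes empty, we may apply the operation on $R_i$.

The expected fraction removed from $\mathcal E_i$ in a round is the probability that the algorithm returns $i$ on $(x_1,\dots,x_N)$. These probabilities sum to one. Removing a fraction $\alpha$ of a set decreases the harmonic number of its size by at least $\alpha$. The sum of these harmonic numbers is initially at most $N(r+1)$, so the expected number of rounds is at most $N(r+1)$.

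Restart whenever twice that number of rounds is exceeded. Each attempt succeeds with probability at least one half, and all queries have size poly. Every application of a rule removes an edge, which bounds the total time. ∎

One further query decides the feasibility of the reduced instance.

*Proof of Theorem 2.* Use $\varepsilon/2$ in place of $\varepsilon$. Insert the vertices one at a time, maintaining a tree decomposition of the current graph. After adding a new vertex to all bags, repeat the following step, unless the width is zero.

Let $K$ be the current width and let $W$ be a largest bag. Decide the feasibility of the current graph with terminal set $W$, using Lemma 14.

- If it is feasible, compute a torso decomposition by Lemma 2(b), and improve the tree decomposition by Proposition 1. Lemma 14 applies to the tested instances, because they have at most $2K+1$ terminals and tree decompositions with bags of size at most $2K+1$.
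- If it is infeasible, the reduced instance gives a minor with at most $s$ edges and treewidth at least $(1-\varepsilon/2)K$. Hence $K\le(1+\varepsilon)t$. Proceed to the next vertex.

Merging a bag into any neighboring bag that contains it keeps the number of bags at most $n$. So there are polynomially many improvements. Throughout, $K\le2t+1$.

After the last vertex we have $t\le K\le(1+\varepsilon)t$. Output the decomposition, and convert the last minor into a topological minor as in the proof of Theorem 1. ∎

## 7 A kernelization lower bound

For small $\varepsilon$, the sparsifier is unlikely to be computable by ordinary preprocessing. This follows from the disjoint union argument of [5] and two known results.

- Bonnet [9] gives a constant $\gamma>1$ and a polynomial-time map from formulas to pairs $(G,a)$, such that $\mathrm{tw}(G)\le a$ for satisfiable formulas and $\mathrm{tw}(G)>\gamma a$ for the others.
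- Drucker [15] shows that NP ⊆ coNP/poly if a polynomial-time algorithm compresses any list of formulas of length at most $n$ into $n^{O(1)}$ bits that determine whether all of them are satisfiable.

**Proposition 3.** *Let $\varepsilon=1-1/\gamma$. Unless NP ⊆ coNP/poly, no deterministic polynomial-time algorithm computes, for every graph of treewidth $t$, a minor with $(t+2)^{O(1)}$ vertices and treewidth at least $(1-\varepsilon)t$.*

*Proof.* Apply Bonnet's map to each formula in a list. For each of the $n^{O(1)}$ values of $a$, take the disjoint union of the graphs with that value, and compute such a minor $G_a$ of it. The pairs $(G_a,a)$ have total size $n^{O(1)}$. All formulas are satisfiable if and only if $\mathrm{tw}(G_a)\le a$ for every $a$. ∎

## 8 Conclusions

Up to any fixed relative error, the treewidth of a graph is witnessed by a topological minor of polynomial size. It can also be computed to that accuracy by solving only instances of polynomial size. This answers the question of Chekuri and Chuzhoy, and it gives a preprocessing guarantee in terms of the treewidth alone. Pathwidth has no analogue of Theorem 1, since trees have unbounded pathwidth while a forest on $r$ vertices has pathwidth $O(\log r)$.

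We did not optimize the exponent, and the present bounds are far from practical. Can the size be reduced to $g(\varepsilon)\,t^{O(1)}$ for some function $g$? It would also be interesting to make Theorem 2 deterministic, or to make it work with an approximate oracle.
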